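# Energy-minimizing harmonic maps with prescribed singular sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge4$, every closed subset of a codimension-three plane in the Euclidean ball $B^n$ is the singular set of an energy-minimizing map into a closed smooth Riemannian manifold. For the round target $S^7$, the same holds in codimension seven after an arbitrarily small smooth change of the domain metric. In particular, singular sets of minimizers can be Cantor sets of non-integer dimension.

## 1. Introduction

Let $B\subset\mathbb R^n$ be the unit ball and $N$ a closed Riemannian manifold. A map $u\in W^{1,2}(B,N)$ is *minimizing* if it minimizes $\int|du|^2$ among all maps with the same trace. Its singular set $\operatorname{sing}u$ is the complement of the largest open set on which it is smooth.

**Known results.** Schoen and Uhlenbeck [SU] proved that $\dim\operatorname{sing}u\le n-3$, and that the singular set is discrete when $n=3$. Simon [S1] proved that it is $(n-3)$-rectifiable for analytic targets. Naber and Valtorta [NV] proved rectifiability and local finiteness of its $\mathcal H^{n-3}$ measure for all smooth targets. For maps $B^4\to S^2$, Hardt and Lin [HL] showed that it consists locally of finitely many points and Hölder curves.

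These results leave open whether the singular set of a minimizer can have gaps at arbitrarily small scales, or fractional dimension. This is the harmonic-map form of Almgren's question about area-minimizing currents.

For area, Simon [S2] constructed stable minimal hypersurfaces, in smooth metrics, that are singular on an arbitrary closed subset of a plane. Liu answered Almgren's question in higher codimension [L1], and recently proved that Simon's examples minimize area [L2]. See also [HS].

For maps, Jiang, Li and Yu [JLY] recently constructed *stationary* harmonic maps with prescribed singular sets, including sets of dimension $n-2$. By [SU], maps with such large singular sets cannot minimize. To my knowledge, no minimizing map with a fractal singular set was known.

**New results.** Throughout, $K$ is nonempty.

**Theorem A.** *Let $n\ge4$, let $K\subset\mathbb R^{n-3}$ be closed, and let $N$ be any closed manifold of dimension at least $n$. There are a smooth metric on $N$ and a map $u$ from the Euclidean ball $B$ to $N$, which is the unique minimizer for its boundary values, such that*
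$$\operatorname{sing}u=(\{0\}\times K)\cap B.$$

**Theorem B.** *Let $n\ge8$ and let $K\subset\mathbb R^{n-7}$ be closed. There are a smooth metric $g$ on $\overline B$, arbitrarily $C^\infty$-close to the Euclidean metric, and a map $u$ from $(B,g)$ to the round sphere $S^7$, which is the unique minimizer for its boundary values, such that $\operatorname{sing}u=(\{0\}\times K)\cap B$.*

By [SU], both the codimension and the bound $n\ge4$ in Theorem A are optimal. Suitable choices of $K$ give:

- singular sets of every Hausdorff dimension in $[0,n-3]$;
- totally disconnected singular sets of positive $\mathcal H^{n-3}$ measure, so the rectifiability in [NV] cannot be improved to a manifold structure near even one point;
- isolated singular points accumulating in the interior.

Theorem B shows that fractal singular sets do not require a non-analytic target. The case where both metrics are analytic is not settled here.

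**Method.** I use the idea of Chen's grafting argument for $\mathbb Z/2$ harmonic 1-forms [C, §3.4], which goes back to Calabi [Ca]. One prescribes the object, builds its conjugate closed form from explicit primitives, and recovers the metric by linear algebra.

In Theorem A, the closed forms make up a calibration extending Lin's null Lagrangian for $x/|x|$ [Li], and they determine the target metric. White [W] earlier used non-analytic warped targets to obtain non-unique tangent maps. In Theorem B, the conjugate form is a flux, and it determines the domain metric.

The two proofs are independent, and notation is local to each section.

## 2. Proof of Theorem A

Write $x=(z,y)\in\mathbb R^3\times\mathbb R^{n-3}$ and $r=|z|$. The indices $i,j$ run over $1,2,3$, and $a,c$ run over $4,\dots,n$. We first work in the target
$$N_1=\{(\zeta,Y)\in\mathbb R^3\times\mathbb R^{n-3}:|\zeta|<4\},\qquad \sigma=|\zeta|,\quad \omega=\zeta/\sigma .$$

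### 2.1. The map

Choose a smooth bounded function $\nu_0$, with bounded derivatives, whose zero set is $K$. For small $\varepsilon>0$ put $\nu(Y)=e^{-1/\varepsilon}\nu_0(Y/\varepsilon)$. It vanishes exactly on $\varepsilon K$, and it tends to $0$ with all derivatives as $\varepsilon\to0$. All constants below are independent of $\varepsilon$.

Fix a smooth function $b_0$ on $[0,\infty)$ such that

- $b_0=\sigma^2/2$ on $[0,1]$;
- $b_0'=(\sigma-2)^2$ on $[7/4,9/4]$;
- $b_0'>0$ except at $0$ and $2$.

Fix $b_1\in C_c^\infty((1,3))$ equal to $\sigma-2$ on $[7/4,9/4]$, and set
$$b=b_0(\sigma)+\nu(Y)^4\,b_1(\sigma).$$
Then $b_\sigma=(\sigma-2)^2+\nu^4$ on $[7/4,9/4]$. On the rest of $[1/2,4]$, $b_\sigma$ has a positive lower bound.

Let $W=\nabla b$ be the Euclidean gradient and $\phi_t$ its flow. The flow preserves $\omega$, and $W=\zeta\cdot\partial_\zeta$ for $\sigma\le1$. Define
$$u(z,y)=\phi_{\log r}(4z/r,\ \varepsilon y),\qquad 0<r<1 .$$

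If $y\in K$, the trajectory has $Y=\varepsilon y$, and $\sigma\downarrow2$ as $r\to0$. So $u(\cdot,y)$ has no limit at $z=0$.

Along any trajectory with $\nu\ne0$ we have
$$|dY/d\sigma|=|b_1\nabla(\nu^4)|/b_\sigma\le C|\nu|.$$
Hence $|d\nu/d\sigma|\le C|\nu|$, so $\nu$ stays away from zero and the trajectory crosses the whole range $0<\sigma<4$. For $y\notin K$ and small $r$, it follows that $u(z,y)=(z/\rho(y),Y(y))$ with $\rho>0$ and $Y$ smooth. Therefore
$$\operatorname{sing}u=\{0\}\times K.$$

Off this set, $u$ is a diffeomorphism from $\{r<1\}$ onto
$$N_*=N_1\setminus Z,\qquad Z=\{\sigma\le2,\ Y\in\varepsilon K\}.$$
We use it to regard $(z,y)$ as a second coordinate system on $N_*$. The symbols $\partial_r,\partial_a$ refer to these coordinates, so $W=r\partial_r$. Put $\rho=r/\sigma$. This is a bounded, smooth, positive function on $N_*$, and $z=\rho\zeta$.

For $\sigma\le1$, both $\rho$ and $y$ depend only on $Y$. Moreover, $\rho\to0$ on approaching $Z$. For $\sigma\ge1$ this holds because $-\log r$ is the time needed to reach $\sigma=4$, which trajectories in $Z$ never do. For $\sigma\le 1$ it follows from the case $\sigma=1$.

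### 2.2. Estimates near $Z$

Call a smooth function or tensor on $N_*$ *tempered* if each of its derivatives in the coordinates $(\zeta,Y)$, including the zeroth, is $O(\rho^{-\delta})$ for every $\delta>0$.

If $f$ is tempered, all derivatives of $\rho f$ tend to zero at $Z$. Hence $\rho f$ extends by zero to a smooth object on $N_1$. If a tempered function $f$ is radial in $\zeta$ and vanishes at $\zeta=0$, then $f/\sigma^2$ is tempered, by Taylor's formula.

**Lemma 1.** *The objects $\log\rho$, $\varepsilon\,dy^a$ and $\varepsilon^{-1}\partial_a$ are tempered. The operator*
$$\mathcal If(z,y)=\int_0^1s^2f(sz,y)\,ds$$
*preserves tempered functions and satisfies $r^{-2}\partial_r(r^3\mathcal If)=f$.*

*Proof.* The formula for $b$ gives $|D^2b|\le C\sqrt{b_\sigma}$ for $1/2\le\sigma\le4$. For $\sigma\le1$ we have $D^2b\ge0$. Since $\dot\sigma=b_\sigma$, Cauchy–Schwarz gives $\int\sqrt{b_\sigma}\le2\sqrt t$ along any trajectory segment of duration $t$.

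The linearized backward flow therefore has norm at most $e^{C\sqrt t}$. So does the linearized forward flow within $\{\sigma\ge1/2\}$. Higher derivatives solve the same linear equation, with forcing polynomial in lower derivatives. By induction, every derivative of these flow maps is $O(e^{\delta t})$ for all $\delta>0$.

On $\{\sigma\ge1/2\}$, the time $t=-\log r$ needed to reach $\sigma=4$ satisfies $e^{-t}\asymp\rho$. The flow crosses $\sigma=4$ uniformly transversally, at $Y=\varepsilon y$. The implicit function theorem gives the claims for $\log\rho$ and $\varepsilon\,dy^a$ on this region. The field $\varepsilon^{-1}\partial_a$ is the image of a constant vector under $D\phi_{-t}$, so it is tempered there too.

For $\sigma\le1$, the functions $\rho$, $y$ and $\partial_aY$ depend only on $Y$, and
$$\partial_a=(\partial_aY)\cdot\partial_Y-(\partial_a\log\rho)\,\zeta\cdot\partial_\zeta .$$
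This extends the estimates to $\sigma\le1$.

Finally, $\mathcal If=\int_0^\infty e^{-3t}f\circ\phi_{-t}\,dt$ and $\rho\circ\phi_{-t}\ge e^{-t}\rho$. Differentiation under the integral shows that $\mathcal If$ is tempered. The last identity is immediate. ∎

In particular $|\partial_au|\le C_\delta r^{-\delta}$. Also $|\nabla_zu|\le C/r$, because $W$ is bounded. So $u\in W^{1,2}_{\rm loc}$.

### 2.3. The forms and the metric

Start with the metric
$$G_0=h_0+F_0^2|d\omega|^2,\qquad h_0=d\sigma^2+|dY|^2,\qquad F_0^2=b+\tfrac12|\nabla b|^2 .$$
It is Euclidean for $\sigma\le1$, hence smooth on $N_1$. Since $r\partial_r=\nabla b$,
$$h_0(\partial_r,\cdot)=db/r,\qquad F_0^2=b+\tfrac r2\,\partial_rb. \tag{1}$$

Define the following functions on $N_*$, all radial in $\zeta$:
$$S_{ac}=\mathcal I\big(2h_0(\partial_a,\partial_c)+\partial_a\partial_cb\big),\qquad E_a=\sum_c(\partial_cS_{ac}-\partial_aS_{cc}),$$
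$$\Gamma_{ac}=\tfrac14\mathcal I\big(r^2(\partial_aE_c-\partial_cE_a)\big),\qquad \alpha_a=\partial_ab-\tfrac12r^2E_a,\qquad C_{ac}=r(S_{ac}+\Gamma_{ac}).$$
Here $h_0(\partial_a,\partial_c)$ is the Euclidean inner product of these fields, since they have no $\omega$-component.

Put $\theta_a=\alpha_a\,dr+\sum_cC_{ac}\,dy^c$. Define 1-forms, antisymmetric in their upper indices, by
$$\vartheta^{ij}=b(\omega_i\,d\omega_j-\omega_j\,d\omega_i),\qquad \vartheta^{ia}=\omega_i\theta_a,\qquad \vartheta^{ac}=-\Gamma_{ac}\,r\,dr .$$
Finally, set
$$\begin{aligned}G=G_0&+\tfrac12(\operatorname{tr}S)|dz|^2+\tfrac12\Big(W\operatorname{tr}S-\sum_a\partial_a\alpha_a\Big)dr^2\\&-\sum_a\Big(E_a-\sum_c\partial_c\Gamma_{ac}\Big)r\,dr\,dy^a+\frac{r^2}8\sum_{a,c}(\partial_aE_c+\partial_cE_a)\,dy^a dy^c .\end{aligned}\tag{2}$$

**Lemma 2.** *$G$ and all the forms $\vartheta^{IJ}$ extend smoothly to $N_1$. The tensors $G-G_0$, $\vartheta^{ia}$ and $\vartheta^{ac}$ vanish to infinite order on $Z$ and are $O(\varepsilon)$ in $C^1$.*

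*Proof.* The form $\vartheta^{ij}=(b/\sigma^2)(\zeta_id\zeta_j-\zeta_jd\zeta_i)$ is smooth. By Lemma 1 and the remark preceding it, the following are tempered:
$$\frac S{\varepsilon^2},\quad\frac E{\varepsilon^3},\quad\frac\Gamma{\varepsilon^4},\quad\frac{\alpha_a}{\varepsilon\sigma^2},\quad\frac{\partial_a\alpha_a}{\varepsilon^2\sigma^2},\quad\frac{W\operatorname{tr}S}{\varepsilon^2\sigma^2}.$$
The forms $dz=d(\rho\zeta)$ and $\sigma\,dr=\rho\,\zeta\cdot d\zeta+\sigma^2d\rho$ are $\rho$ times tempered forms. Also
$$\vartheta^{ia}=\frac{\alpha_a}{\sigma^2}\,\zeta_i\,\sigma\,dr+\rho\zeta_i\sum_c(S_{ac}+\Gamma_{ac})\,dy^c .$$
Thus $\vartheta^{ia}$, $\vartheta^{ac}$ and every correction term in (2) equal $\varepsilon\rho$ times a tempered tensor. ∎

For small $\varepsilon$, $G$ is therefore a Riemannian metric. Where $\sigma>0$ it has the form $h+F^2|d\omega|^2$, with $h$ a metric in the variables $(\sigma,Y)$.

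### 2.4. The calibration inequality

For an $n$-tuple $P=(P_1,\dots,P_n)$ of tangent vectors at a point of $N_1$, set
$$Q(P)=\sum_I|P_I|_G^2-\sum_{I<J}d\vartheta^{IJ}(P_I,P_J).$$

**Lemma 3.** *For small $\varepsilon$, $Q\ge0$ everywhere, and $Q(\partial_1u,\dots,\partial_nu)=0$ for $r>0$.*

*Proof.* By continuity we may assume $\sigma>0$. Since $Q$ is invariant under simultaneous rotations of $z$ and $\zeta$, we may assume $\omega=e_3$.

*Decomposition.* Let $X_I$ be the $(\sigma,Y)$-part of $P_I$. Put $\omega_{I\mu}=d\omega_\mu(P_I)$ for $\mu=1,2$, and write
$$\begin{pmatrix}\omega_{11}&\omega_{12}\\ \omega_{21}&\omega_{22}\end{pmatrix}=\begin{pmatrix}p+q_1&s+q_2\\-s+q_2&p-q_1\end{pmatrix}.$$
Set $\theta_3=db$, and let $k$ run over $3,\dots,n$. At our point,
$$d\vartheta^{12}=2b\,d\omega_1\wedge d\omega_2,\qquad d\vartheta^{\mu k}=d\omega_\mu\wedge\theta_k,\qquad d\vartheta^{3a}=d\theta_a .$$
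Consequently
$$Q=Q_1+Q_2+2(F^2-b)s^2+2(F^2+b)(q_1^2+q_2^2),\tag{3}$$
where
$$Q_1=2(F^2-b)p^2+\sum_k\big(|X_k|_h^2-2p\,\theta_k(X_k)\big)-\sum_ad\theta_a(X_3,X_a)-\sum_{a<c}d\vartheta^{ac}(X_a,X_c),$$
$$Q_2=\sum_\mu\Big(|X_\mu|_h^2+\sum_k\big(F^2\omega_{k\mu}^2+\omega_{k\mu}\theta_k(X_\mu)\big)\Big).$$

*The kernel.* For $P=du$ we have $(p,X_3,X_a)=(1/r,\partial_r,\partial_a)$, and all other variables vanish. We claim that the differential of $Q_1$ vanishes at this vector. Differentiating in $p$, in the components of $X_3$, and in the components of $X_a$, gives the conditions
$$\begin{aligned}
F^2&=b+\tfrac r2\Big(\partial_rb+\sum_aC_{aa}\Big),\\
h_{rr}&=\frac{\partial_rb}r+\tfrac12\sum_a(\partial_rC_{aa}-\partial_a\alpha_a),&
h_{ra}&=\frac{\partial_ab}r+\tfrac12\sum_c(\partial_aC_{cc}-\partial_cC_{ca}),\\
h_{ar}&=\frac{\alpha_a}r+\frac r2\sum_c\partial_c\Gamma_{ac},&
h_{ac}&=\frac{\partial_r(r^2C_{ac})}{2r^2}-\tfrac12\partial_c\alpha_a .
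\end{aligned}$$
The right sides for $h_{ra}$ and $h_{ar}$ both equal
$$\frac{\partial_ab}r-\frac r2\Big(E_a-\sum_c\partial_c\Gamma_{ac}\Big).$$
By the identity for $\mathcal I$, the right side for $h_{ac}$ equals
$$h_0(\partial_a,\partial_c)+\frac{r^2}8(\partial_aE_c+\partial_cE_a).$$
All five conditions now follow from (1) and (2). So $du$ lies in the kernel of the bilinear form of $Q$, and $Q(du)=0$.

*The unperturbed form.* Let $Q^0$ be the form obtained from $G_0$ and the $\vartheta^{ij}$ alone. Then
$$Q_1^0=|X_3-p\nabla b|^2+\sum_a|X_a|^2 .$$
The form $Q_2^0$ is positive definite, since $F_0^2-\frac14|\nabla b|^2\ge b>0$. Also $F_0^2\ge b$. Hence $Q^0\ge0$, which proves the lemma on $Z$.

*Points of $N_*$ with $\sigma\ge1/2$.* Here $Q_2^0$ and $Q_1^0|_{p=0}$ are uniformly positive definite. By Lemma 2, so are $Q_2$ and $Q_1|_{p=0}$ for small $\varepsilon$. Since $Q_1$ has a kernel vector with $p\ne0$, it follows that $Q_1\ge0$. Taking all $X_k=0$ gives $F^2\ge b$. Now (3) gives $Q\ge0$.

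*Points of $N_*$ with $\sigma<1$.* In Cartesian coordinates, let $P'$ be the upper left $3\times3$ block of $P$. Then
$$Q^0=|P|^2-\tfrac12\big((\operatorname{tr}P')^2-\operatorname{tr}(P'^2)\big).$$
On the hyperplane $\operatorname{tr}P'=0$ this is at least $\frac12|P|^2$, so $Q$ is positive definite there for small $\varepsilon$. The kernel vector $du$ has $\operatorname{tr}P'=3/\rho\neq0$. Hence $Q\ge0$. ∎

### 2.5. Conclusion

If $\dim N>n$, replace $N_1$ by its product with a Euclidean factor. Lemma 3 remains true.

The set $T=\overline{u(B_{3/4})}$ is compact in $N_1$. Multiply the forms $\vartheta^{IJ}$ by a compactly supported cutoff equal to $1$ on an open set $O\supset T$. Embed $N_1$ in a chart of $N$, and extend $G$ from a neighborhood of the support to a metric on $N$. Then multiply this metric by a function that is at least $1$, equals $1$ near $T$, and is very large outside $O$. Now $Q\ge0$ on all of $N$, and still $Q(du)=0$ on $B_{3/4}$.

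Let $\vartheta$ be a smooth 1-form on $N$ and $w$ a $W^{1,2}$ map into $N$. In distributions,
$$d\vartheta(\partial_Iw,\partial_Jw)=\partial_I\big(\vartheta(\partial_Jw)\big)-\partial_J\big(\vartheta(\partial_Iw)\big).$$
To see this, extend $\vartheta$ with compact support to an ambient Euclidean space and mollify $w$. If $w=u$ outside $B_{1/2}$, we obtain
$$\int_{B_{1/2}}|dw|^2-\int_{B_{1/2}}|du|^2=\int_{B_{1/2}}Q(dw)\ge0 .$$
So $u$ minimizes in $B_{1/2}$.

Any other minimizer in $B_{1/4}$ with the same trace extends by $u$ to a minimizer in $B_{1/2}$. By [SU], both maps are smooth off a closed set of dimension at most $n-3$, whose complement is connected. Smooth harmonic maps on a connected domain that agree on an open set coincide [Sa]. Thus $u$ is the unique minimizer in $B_{1/4}$.

Applying the construction to $K/4$ and rescaling proves Theorem A. ∎

## 3. Proof of Theorem B

Now write $x=(z,y)\in\mathbb R^7\times\mathbb R^{n-7}$, $r=|z|$, and $\hat z=(z/r,0)\in S^7$. Let $\Pi_v$ be the projection of $\mathbb R^8$ onto $v^\perp$, and let $\pi(p)=p/|p|$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and supported in $[0,2)$.

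Let $J$ be the standard complex structure on $\mathbb R^8$, with $Je_7=e_8$. We seek $u=e^{y_1J}v$. Put $D_{y_1}=\partial_{y_1}+J$, and $D_I=\partial_I$ for the other coordinates. Since $J^2=-1$, the Euclidean tension field of $u$ is $e^{y_1J}\mathcal T(v)$, where
$$\mathcal T(v)=\Pi_v\sum_ID_ID_Iv=\Delta v+|\nabla v|^2v+2\Pi_vJ\partial_{y_1}v .$$
We will use Hardy's inequality
$$\int|\nabla_z\varphi|^2\ge\frac{25}4\int\frac{|\varphi|^2}{r^2}.\tag{4}$$

### 3.1. Two harmonic maps in seven variables

**A smooth map.** Let $U(\zeta)=(\cos\Psi\,\zeta/|\zeta|,\ \sin\Psi)$ be the smooth equivariant harmonic map $\mathbb R^7\to S^7$ with $\Psi=\pi/2-|\zeta|+O(|\zeta|^3)$ at the origin [JK]. In the variable $t=\log|\zeta|$, the function $X=-\Psi_t$ satisfies
$$X_t=-5X+6\sin\Psi\cos\Psi .$$
For $0<\Psi<\pi/2$, the region $0<X<2\sin\Psi$ is forward invariant. Indeed, $X_t>0$ on its lower edge, and $(X-2\sin\Psi)_t=10\sin\Psi(\cos\Psi-1)<0$ on its upper edge.

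So $\Psi$ decreases to $0$. The exponents at this equilibrium are $-2$ and $-3$, and the bound $X<2\sin\Psi$ excludes the second. Therefore
$$|\nabla U|^2=\frac{X^2+6\cos^2\Psi}{|\zeta|^2}\le\frac6{|\zeta|^2},\qquad \Psi\asymp X\asymp|\zeta|^{-2}\quad\text{for }|\zeta|\ge1 .\tag{5}$$
By the equation, all $t$-derivatives of $\Psi$ are $O(|\zeta|^{-2})$ at infinity. The map $U$ is a diffeomorphism onto the open upper hemisphere.

**Linear theory.** For $V=\hat z$ or $V=U$, let $\mathcal L_V\varphi=\Pi_V\Delta\varphi+|\nabla V|^2\varphi$, acting on sections $\varphi\perp V$. Let $C^{l,1/2}_\beta$ be the weighted Hölder space of sections of size $r^\beta$ on $\mathbb R^7\setminus0$, respectively $(1+r)^\beta$ on $\mathbb R^7$.

We use the following standard facts about conical elliptic operators [LM, M]. For $\beta$ outside a discrete exceptional set:

- $\mathcal L_{\hat z}:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ is an isomorphism;
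- $\mathcal L_U:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ is Fredholm, with cokernel dual to its kernel in weight $-5-\beta$.

For $\beta>0$ that kernel is zero, by integration by parts, (4) and (5). So $\mathcal L_U$ has a bounded right inverse $R_\beta$. By Schauder estimates, $R_\beta$ is bounded in all the higher weighted norms.

**A singular map.** Let $H=z_7^2/r^2-1/7$ and $\gamma=(\sqrt{57}-5)/2\in(1,4/3)$. Since $\gamma(\gamma+5)-14+6=0$, the section $\varphi_0=r^\gamma He_8$ satisfies $\mathcal L_{\hat z}\varphi_0=0$. We integrate this Jacobi field as in [CHS].

For small $\varphi\perp\hat z$, the map $\sqrt{1-|\varphi|^2}\,\hat z+\varphi$ is harmonic exactly when $\mathcal L_{\hat z}\varphi=\mathcal Q(\varphi)$. Here $r^2\mathcal Q$ is a smooth function of $(\hat z,\varphi,r\nabla\varphi)$ that vanishes to second order in $(\varphi,r\nabla\varphi)$.

Fix a non-exceptional $\beta\in(\gamma,2\gamma)$. On the unit ball of $C^{2,1/2}_\beta$, the map
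$$\varphi_1\mapsto\mathcal L_{\hat z}^{-1}\big[\chi(r/r_1)\,\mathcal Q(\varphi_0+\varphi_1)\big]$$
has size $O(r_1^{2\gamma-\beta})$ and Lipschitz constant $O(r_1^\gamma)$. For small $r_1$, its fixed point gives a harmonic map on $\{0<r<r_1\}$ with
$$v_0=\hat z+r^\gamma He_8+O(r^\beta).\tag{6}$$
The same bound holds for all scale-invariant derivatives of the remainder.

### 3.2. Grafting, with an error of infinite order

Fix a small $r_0<r_1/2$, depending only on $U$ and $v_0$. Replace $K$ by $r_0K$. We construct the example on $B_{r_0}$ and rescale at the end.

Let $d$ be a regularized distance to $K$ [St, Ch. VI]. It is smooth off $K$, comparable to $\operatorname{dist}(\cdot,K)$, and satisfies $|\partial^\kappa d|\le C_\kappa d^{1-|\kappa|}$. For a large parameter $L$ and $y\notin K$, put
$$\lambda(y)=e^{-L-1/d(y)},\qquad\rho=(r^2+\lambda^2)^{1/2}.$$
Every derivative of $\log\lambda$ is $O(\lambda^{-\delta})$ for every $\delta>0$.

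Write $f\in\mathcal A^j$ if, on $\{r<2r_0,\ y\notin K\}$,
$$|\partial_z^\alpha\partial_y^\kappa f|\le C_{\alpha,\kappa,\delta}\,\lambda^{-\delta}\rho^{j-|\alpha|}\qquad\text{for all }\alpha,\kappa\text{ and all }\delta>0,$$
with constants independent of $L$. Exponents add under multiplication, and $\lambda\mathcal A^j\subset\mathcal A^{j+1}$. A smooth function of a map in $\mathcal A^0$ with values in a fixed compact set is again in $\mathcal A^0$.

Call $f$ *negligible* if $f\in\lambda\mathcal A^j$ for all $j$. A negligible function extends smoothly by zero across $\{y\in K\}$, and it tends to $0$ in $C^\infty$ as $L\to\infty$.

From now on $U$ denotes $U(z/\lambda(y))$, and $\mathcal L_U$ acts in the variable $z$. Define
$$v_1=\pi\Big(U+\big(1-\chi(r/\lambda)\big)(v_0-\hat z)\Big).$$
Then $v_1-U\in\mathcal A^\gamma$ and $\partial_yv_1\in\lambda^2\mathcal A^{-2}$. With a constant independent of $K$ and $r_0$,
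$$|v_1-U|+\rho|\nabla_z(v_1-U)|\le C\rho^\gamma.\tag{7}$$

**Lemma 4.** *There is a sphere-valued map $v$ such that $v-v_1\in\lambda\mathcal A^0$ and $\mathcal T(v)$ is negligible.*

*Proof.* *Initial error.* We claim that $\mathcal T(v_1)\in\lambda\mathcal A^{\gamma-3}$. The terms containing $y$-derivatives lie in $\lambda^2\mathcal A^{-2}$, which suffices.

Let $\tau_z$ be the tension field in $z$ alone. For $r\le2\lambda$, the claim follows from $\tau_z(U)=0$ and $v_1-U\in\mathcal A^\gamma$. For $r\ge2\lambda$, consider
$$\Phi(s,t)=\tau_z\Big(\pi\big(\hat z+s(U-\hat z)+t(v_0-\hat z)\big)\Big).$$
It vanishes at $(0,0)$, $(1,0)$ and $(0,1)$. Hence
$$\tau_z(v_1)=\int_0^1\!\!\int_0^1\partial_s\partial_t\Phi\,ds\,dt\in\lambda^2\mathcal A^{\gamma-4}\subset\lambda\mathcal A^{\gamma-3}.$$

*One correction.* Let $\varphi\in\lambda\mathcal A^0$ and $\psi\in\lambda\mathcal A^j$ be uniformly small, with $j>0$ and $\psi\perp U$. Put $w=\pi(v_1+\varphi)$ and $w'=\pi(v_1+\varphi+\psi)$. Since $v_1+\varphi-U\in\mathcal A^1$ and $d\pi_U\psi=\psi$, we have $w'-w-\psi\in\lambda\mathcal A^{j+1}$. Expanding the polynomial expression for $\mathcal T$ gives
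$$\Pi_U\big(\mathcal T(w')-\mathcal T(w)\big)-\mathcal L_U\psi\in\lambda\mathcal A^{j-1}.\tag{8}$$
Also $\mathcal T(w')\perp w'$ and $\langle w',U\rangle\ge1/2$. So $\mathcal T(w')$ lies in any of our classes that contains $\Pi_U\mathcal T(w')$.

Suppose $\mathcal T(w)\in\lambda\mathcal A^{j-2}$, with $j$ non-exceptional. Set
$$f(\zeta,y)=\lambda^{1-j}\big[\chi(r/r_0)\,\Pi_U\mathcal T(w)\big](\lambda\zeta,y),\qquad\psi=-\lambda^{j+1}(R_jf)(z/\lambda,y).$$
Every $y$-derivative of $f$ is $O(\lambda^{-\delta})$ in each space $C^{l,1/2}_{j-2}$. Since $R_j$ does not depend on $y$, we get $\psi\in\lambda\mathcal A^j$.

Multiply $\psi$ by $\chi(\rho/\epsilon)$. This changes it by a negligible term. For small $\epsilon$, it also makes $\psi$ as small as we like, both uniformly and in any finite number of seminorms of $\lambda\mathcal A^{j-1/2}$. By (8), $\mathcal T(w')\in\lambda\mathcal A^{j-1}$.

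*Summation.* Choose non-exceptional numbers $j_0<j_1<\cdots\to\infty$ with $0<j_0\le\gamma-1$ and $j_{l+1}\le j_l+1$. Apply the correction repeatedly. Arrange that $\psi_l$ is at most $2^{-l-10}$, both uniformly and in the first $l$ of the countably many seminorms of $\lambda\mathcal A^{j_l-1/2}$.

Then $\sum_{l\ge l_0}\psi_l$ converges in $\lambda\mathcal A^{j_{l_0}}$ for each $l_0$. Hence $v=\pi(v_1+\sum\psi_l)$ has the required properties. ∎

Set $v=v_0$ for $y\in K$. Away from $z=0$, all derivatives of $v-v_0$ are locally $O(\lambda^{1/2})$. So $v$ is smooth off $\{0\}\times K$. By (6), it is discontinuous at each point of that set.

### 3.3. Full rank

The next lemma plays the role of the nonvanishing of the grafted 1-form in [C].

**Lemma 5.** *If $r_0$ is small and then $L$ is large, $Dv:\mathbb R^n\to v^\perp$ has a $7\times7$ minor of absolute value at least $c>0$, in orthonormal frames, at every point with $y\notin K$. Moreover, $r^2|Dv|^2\le6.05$.*

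*Proof.* Below, $o(1)$ denotes a quantity made small by these two choices. The upper bound follows from (5), (7), $v-v_1\in\lambda\mathcal A^0$ and $\partial_yv_1\in\lambda^2\mathcal A^{-2}$.

For $r\le4\lambda$, the map $v$ is $C^1$-close in the variable $z/\lambda$ to the embedding $U$. This gives the minor there.

For $r\ge2\lambda$, put $\mu=(\lambda/r)^2+r^\gamma$ and $e=(-\sin\Psi\,z/r,\ \cos\Psi)$. Since $\gamma<4/3$, we have $\lambda=(\lambda/r)\,r\le C\mu^{5/4}$. Hence $\lambda^{9/10}=o(1)\mu$. Let $\xi_1,\dots,\xi_6$ be an orthonormal basis of $z^\perp$. From (5) and (6),
$$r\partial_{\xi_i}v=\cos\Psi\,\xi_i+o(1),\qquad r\partial_rv=(-X+\gamma r^\gamma H)\,e+o(1)\mu .$$
Here $X\asymp(\lambda/r)^2$, and $\cos\Psi$ has a positive lower bound.

Fix a large constant $M$. We have $-X+\gamma r^\gamma H\le-c\mu$ when $(\lambda/r)^2\ge Mr^\gamma$. The same holds when $|z_7|\le r/4$, because then $H\le\frac1{16}-\frac17$. In both cases the $z$-minor is at least $cr^{-7}\mu$ in absolute value.

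In the remaining region, $\lambda\le Cr^{3/2}$. Hence $v=\hat z+o(1)$ and $\partial_yv=o(1)$, so $D_{y_1}v=J\hat z+o(1)$. Since $|\langle J\hat z,e_8\rangle|=|z_7|/r\ge1/4$, the minor formed from $D_{y_1}v$ and the $\partial_{\xi_i}v$ is at least $cr^{-6}$ in absolute value. ∎

### 3.4. The flux and the metric

**Lemma 6.** *There are negligible sections $\mathcal J^1,\dots,\mathcal J^7$ of $v^\perp$ such that*
$$\Pi_v\sum_i\partial_{z_i}\mathcal J^i=-\mathcal T(v)\qquad\text{and}\qquad\sum_i\mathcal J^i\otimes\partial_{z_i}v\ \text{ is symmetric.}$$

*Proof.* We work on each slice $y=\mathrm{const}\notin K$. Regard $\mathcal J$ as a vector density and $\mathcal T(v)$ as a density. Both conditions are then invariant under changes of the $z$-coordinates.

*The core.* There is a linear operator, continuous in $C^\infty$, that solves $\operatorname{div}S=f$ on the upper hemisphere for a symmetric tensor $S$, given a vector field $f$ supported there. Indeed, the operator $\xi\mapsto\operatorname{div}(\mathrm{Lie}_\xi\, g_{S^7})$ is elliptic and self-adjoint, and its kernel consists of the Killing fields. One makes $f$ orthogonal to them by adding a field supported in the lower hemisphere and depending linearly on $f$.

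On $\{r<4\lambda\}$, use $v$ itself as the coordinate map. Apply this operator to the density $-\chi(2r/\lambda)\mathcal T(v)$, and multiply the resulting flux by $\chi(r/\lambda)$. This flux satisfies the symmetry condition. It is negligible, since the data are $O(\lambda^j)$ with all derivatives, for every $j$. It remains to solve the problem for a negligible right side $f$ that vanishes on $\{r\le\lambda/2\}$.

*The exterior.* On $\{r>\lambda/4\}$, write $v=(\cos\psi\,\omega,\ \sin\psi)$ with $\omega\in S^6$. On each sphere $r=\mathrm{const}$, the map $\omega$ is $C^1$-close to $z/r$, and $\cos\psi\ge c>0$. So $(t,\omega)$ are coordinates, where $t=\log r$.

Put $e=(-\sin\psi\,\omega,\ \cos\psi)$. For a function $a$ and a $t$-dependent vector field $\eta$ on $S^6$, take the flux
$$\mathcal J=\partial_t\otimes(\partial_\eta v+a\,e)+\eta\otimes\partial_tv .$$
It satisfies the symmetry condition, because $\partial_tv=\psi_te$. Its projected divergence is
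$$\frac{\partial_t(\cos^2\psi\;\eta)}{\cos\psi}+\Big(\partial_ta+\partial_t(\partial_\eta\psi)+\operatorname{div}_{S^6}(\psi_t\eta)\Big)e .$$
Set this equal to $f$. Integrate in $t$, starting from zero at $r=\lambda/2$, first for $\eta$ and then for $a$.

In these coordinates, negligibility means that all derivatives are $O(\lambda^{1-\delta}e^{jt})$ for all $j$ and all $\delta>0$. Outward integration preserves these bounds. Adding the two fluxes proves the lemma. ∎

Regard $\mathcal J$ as a linear map $\mathbb R^n\to v^\perp$ whose $y$-columns vanish. Put $P=Dv$ and $R=P^T(PP^T)^{-1}$, with the inverse taken on $v^\perp$. By Lemma 5, each derivative of $R$ is $O(\lambda^{-\delta}\rho^{-l})$ for some $l$. Since $\mathcal JP^T$ is symmetric, the matrix
$$\Lambda=R\mathcal J+(R\mathcal J)^T-R\,(\mathcal JP^T)\,R^T$$
is symmetric and negligible, and it satisfies $P\Lambda=\mathcal J$.

Thus $A=I+\Lambda$ extends smoothly across $\{y\in K\}$, tends to $I$ in $C^\infty$ as $L\to\infty$, and satisfies
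$$\Pi_v\sum_{I,I'}D_I\big(A^{II'}D_{I'}v\big)=\mathcal T(v)+\Pi_v\sum_i\partial_{z_i}\mathcal J^i=0 .$$
The left side also vanishes where $y\in K$ and $z\ne0$. At such points $(v,A)$ agrees with $(v_0,I)$ to infinite order, and $\mathcal T(v_0)=0$.

Define $g=(\det A)^{1/(n-2)}A^{-1}$, so that $\sqrt{\det g}\;g^{-1}=A$. Then $u=e^{y_1J}v$ is harmonic for $g$ off $\{0\}\times K$.

### 3.5. Minimality

We finish with the Hardy inequality argument of [JK]. By Lemma 5, and by (6) over $K$, for large $L$ we have
$$A\ge0.99\,I,\qquad e(u):=A(\nabla u,\nabla u)\le6.1/r^2 .$$
So $u\in W^{1,2}$. The plane $z=0$ has zero capacity, so $-\operatorname{div}(A\nabla u)=e(u)u$ holds weakly on the whole ball.

Let $w$ be any sphere-valued competitor, and put $\varphi=w-u\in W_0^{1,2}$. Then $2\langle u,\varphi\rangle=-|\varphi|^2$. The weak equation and (4) give
$$\int e(w)-\int e(u)=\int\big(A(\nabla\varphi,\nabla\varphi)-e(u)|\varphi|^2\big)\ge\Big(0.99\cdot\frac{25}4-6.1\Big)\int\frac{|\varphi|^2}{r^2}.$$
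The constant is positive, so $u$ is the unique minimizer. Rescaling $B_{r_0}$ to $B$ and taking $L$ large proves Theorem B. ∎
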